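\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\covol}{covol}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\TT{\mathbb{T}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\fr{\mathrm{free}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
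\numberwithin{lemma}{section}

\begin{document}

\title[The Hasse principle for linear subspaces]
{The Hasse principle for linear subspaces on smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $d\geq3$ over a number field. For which $r$ does the scheme of $r$-planes on $X$ satisfy the Hasse principle? When this scheme is smooth, we prove the Hasse principle and weak approximation for all $r$ such that it is Fano, apart from a number of values bounded independently of $n$. Thus $n\geq(1+o(1))r^{d-1}/(d-1)!$ suffices. For arbitrary smooth $X$ the same holds for free $r$-planes, whereas the full scheme can fail the Hasse principle in every large dimension. The proof uses the geometry of lines and the circle method.
\end{abstract}

\maketitle

\section{Introduction}
A variety $Y$ over a number field $k$ satisfies the \emph{Hasse principle} if it has a rational point as soon as $Y(k_v)\neq\emptyset$ for all places $v$, and \emph{weak approximation} if $Y(k)$ is dense in $\prod_vY(k_v)$. Our subject is these properties for the scheme $F_r(X)$ of $r$-planes (linear subspaces of dimension $r$) on a variety $X\subset\PP^n$. Here the Hasse principle asserts that $X$ contains an $r$-plane over $k$ if it contains one over each completion.

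Birch \cite{Bir57} proved that a hypersurface of odd degree $d$ contains a rational $r$-plane once $n$ is large enough in terms of $d$, $r$ and $k$. By the work of Brauer \cite{Bra45} and Peck \cite{Pec49}, this holds in every degree if $k$ is totally imaginary. For cubics, Wooley \cite{Woo97} obtained a bound of order $r^2$. For smooth hypersurfaces of any degree, Brandes \cite{Bra14,Bra17} proved an analytic Hasse principle when
$$n+1>2^d(d-1)\binom{r+d}{d},$$
which is a bound of order $r^d$.

In low dimension, Jahnel and Loughran \cite{JL15,JL16} found failures of the Hasse principle for lines on del Pezzo surfaces and on diagonal surfaces. Recently Browning, Chan and Rome \cite{BCR26} proved the Hasse principle for $r$-planes on smooth intersections of two quadrics when $n\geq3r+7$, and found rational lines on smooth cubics when $n\geq22$.

Geometry suggests what the correct range should be. If $X$ is a general hypersurface of degree $d\geq 3$, then $F_r(X)$ is smooth, with canonical bundle $\mathcal{O}\big(\binom{r+d}{d-1}-n-1\big)$ \cite{DM98}. It is therefore Fano when
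\begin{equation}\label{eqn:Fano}
n+1>\binom{r+d}{d-1}.
\end{equation}
In this range a conjecture of Colliot-Th\'el\`ene \cite{CT03} predicts that the Brauer--Manin obstruction is the only one. When the opposite strict inequality holds, $F_r(X)$ is of general type. The Bombieri--Lang conjecture then forbids weak approximation whenever $F_r(X)$ has positive dimension and is everywhere locally soluble.

Our main result proves Colliot-Th\'el\`ene's conjecture for $F_r(X)$ in almost all of the range \eqref{eqn:Fano}. In order to include every smooth $X$, we call an $r$-plane $\Pi\subset X$ \emph{free} if $\HH^1(\Pi,N_{\Pi/X}(-1))=0$. For lines this is the usual notion. For a hypersurface it means that the partial derivatives of the equation of $X$ span the forms of degree $d-1$ on $\Pi$. The free planes form a smooth open subscheme $F_r^{\fr}(X)\subset F_r(X)$.

\begin{theorem}\label{thm:main}
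Let $d\geq3$ and let $k$ be a number field. There is an integer $c$, depending only on $d$ and $[k:\QQ]$, with the following property. Let $X\subset\PP^n$ be a smooth hypersurface of degree $d$ over $k$, and let $r\geq0$ satisfy
\begin{equation}\label{eqn:range}
n+1>\binom{r+c+d}{d-1}.
\end{equation}
\begin{enumerate}
\item The scheme $F_r^{\fr}(X)$ is non-empty and geometrically integral, and it satisfies the Hasse principle and weak approximation.
\item If $F_r(X)$ is smooth, then it satisfies the Hasse principle and weak approximation.
\end{enumerate}
\end{theorem}

For given $n$, roughly $((d-1)!\,n)^{1/(d-1)}$ values of $r$ satisfy \eqref{eqn:Fano}, and the theorem covers all but the $c$ largest. Equivalently, it applies when
$$n\geq\frac{r^{d-1}}{(d-1)!}+O_{d,k}(r^{d-2}).$$
The leading term is best possible. In $(1)$ this is unconditional, as there are no free planes when $n-r<\binom{r+d-1}{d-1}$. For weak approximation in $(2)$ it would follow from the Bombieri--Lang conjecture.

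We deduce Theorem \ref{thm:main} from a result for complete intersections. For equations of degrees $d_i$ in $\PP^n$, put
\begin{equation}\label{eqn:LRN}
L_r=\sum_i\binom{r+d_i-2}{d_i-1},\quad R_r=\sum_i\binom{r+d_i-2}{d_i-2},\quad N_r=n+1-r-L_r.
\end{equation}

\begin{theorem}\label{thm:ci}
For each $d\geq2$ there is an integer $C(d)$ with the following property. Let $X\subset\PP^n$ be a smooth complete intersection over a number field $k$, with equations of degrees $2\leq d_i\leq d$. Suppose that
$$N_r\geq C(d)[k:\QQ]R_r.$$
Then $F_r^{\fr}(X)$ is non-empty and geometrically integral, and it satisfies the Hasse principle and weak approximation. It has a $k_v$-point for all $v$ outside a finite set which depends only on $k$, $n$, $r$ and the $d_i$.
\end{theorem}

The local conditions at the remaining places are hypotheses: we do not prove $p$-adic solubility for small $p$ in this range. We have also made no attempt to optimise $C(d)$.

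At the cost of a factor of two, a theorem of Beheshti and Riedl \cite{BR21} lets us replace the free locus by the smooth locus.

\begin{theorem}\label{thm:smooth}
Let $d$, $k$ and $c$ be as in Theorem \ref{thm:main}. If $r\geq c(d-1)$ and $n\geq2\binom{r+d-1}{d-1}+r$, then for every smooth hypersurface $X\subset\PP^n$ of degree $d$ over $k$, the smooth locus of $F_r(X)$ satisfies the Hasse principle and weak approximation.
\end{theorem}

Some restriction on the local planes is unavoidable, however large $n$ may be.

\begin{theorem}\label{thm:fail}
Let $d\geq4$ be even, let $r\geq1$, and let $k$ be a number field with a real place. For every $n\geq(r+1)(d^2+2)$ there is a smooth hypersurface of degree $d$ in $\PP^n$ over $k$ which fails the Hasse principle for $r$-planes.
\end{theorem}

So for $d\geq3$ and $r\geq1$, all smooth hypersurfaces of degree $d$ and sufficiently large dimension satisfy the Hasse principle for $r$-planes precisely when $d$ is odd or $k$ is totally imaginary.

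To prove Theorem \ref{thm:ci} we build a plane one point at a time. Each new point has to satisfy $L_r$ linear equations, which cost one variable each, and $R_r$ equations of higher degree. We show that at a general stage these define a smooth complete intersection. This is an instance of the iterated families of lines studied by Araujo and Castravet \cite{AC12}; a fibration of the same kind is used in \cite{BCR26} for two quadrics.

We then need the Hasse principle for smooth complete intersections of $R$ forms of differing degrees in $O(R)$ variables. The theorems of Birch \cite{Bir62}, Browning and Heath-Brown \cite{BHB17}, and Frei and Madritsch \cite{FM17} require at least of the order of $R^2$ variables. Rydin Myerson \cite{RM18,RM19,RM17} obtained linear bounds for quadrics, for cubics, and for general forms of a single degree; see also \cite{KY26} for quadrics. These results do not cover our fibres, so we prove what is needed in \S\ref{sec:sums} and \S\ref{sec:points}. We use Rydin Myerson's repulsion argument, which goes back to Bentkus and G\"otze \cite{BG99}, and apply it to exponential sums over the variety cut out by the equations of lower degree.

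\subsection{Examples}
\subsubsection{Cubics and quartics}
For a cubic, the $r$-planes through a given $(r-1)$-plane are described by $r(r+1)/2$ linear equations, $r$ quadrics and one cubic. Theorem \ref{thm:main} applies for $n\geq r^2/2+O(r)$. For a quartic it applies for $n\geq r^3/6+O(r^2)$, whereas the bound of Brandes is asymptotic to $2r^4$.

\subsubsection{A counter-example}
For $n\geq35$, the smooth quartic
$$(u+w\sqrt2)^4+(u-w\sqrt2)^4=y_1^4+\dots+y_{n-1}^4$$
is defined over $\QQ$. It visibly contains a real line, and it contains a $p$-adic line with $u=w=0$ for every $p$. On any real line, however, each $y_j$ is a multiple of $u+w\sqrt2$ or of $u-w\sqrt2$. Hence there is no rational line. The details are in \S\ref{sec:counter}.

\subsection*{Notation}
We write $e(t)=\exp(2\pi it)$ and $\TT=\RR/\ZZ$, and $g(x)=\exp(-\pi|x|^2)$ for a real vector $x$ of any length. The symbol $\|\cdot\|$ is the distance to the nearest integer vector in the maximum norm. If $f$ is a form of degree $j$, then $T_f(h_1,\dots,h_j)=\partial_{h_1}\cdots\partial_{h_j}f$ is its associated multilinear form. Implied constants may depend on the rational forms under discussion and on fixed exponents. They never depend on $P$, $H$, $\delta$, $a$, or on the real phases which occur in exponential sums.

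\section{Generalities}

\subsection{Systems of forms}

\begin{definition}
A \emph{system} in $N$ variables is a finite-dimensional graded $\QQ$-vector space $\cV=\bigoplus_{j\geq2}\cV_j$, where $\cV_j$ consists of forms of degree $j$ in $\QQ[x_1,\dots,x_N]$. Its \emph{degree} is the largest $j$ with $\cV_j\neq0$, and its \emph{weight} is $D(\cV)=\sum_jj\dim\cV_j$. Its \emph{rank} is the least codimension in $\CC^N$ of
$$\Sing f=\{\nabla f=0\},$$
as $f$ runs over the non-zero elements of the spaces $\cV_j\otimes\CC$.

A system $\cW$ in vector variables $z_1,\dots,z_m$, each of length $N$, is \emph{derived} from $\cV$ if every element of $\cW_j$ is a linear combination of forms $T_G(z_{\mu_1},\dots,z_{\mu_j})$ with $G\in\cV_j$.
\end{definition}

Bases of systems will always consist of forms with integer coefficients. We write $\cV_{<j}$ and $\cV_{\leq j}$ for the obvious subsystems.

\begin{lemma}\label{lem:rank}
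Let $\cV$ be a system of degree at most $d$, dimension at most $R$ and rank at least $K$.
\begin{enumerate}
\item[$(a)$] A system derived from $\cV$ in $m$ vector variables has dimension at most $m^dR$ and rank at least $K$.
\item[$(b)$] Let $G_1,\dots,G_s$ be a basis of $\cV_j$. The variety of $h=(h_1,\dots,h_{j-1})$ for which the linear forms $T_{G_\nu}(h,\cdot)$ are dependent has codimension at least $K-R$.
\item[$(c)$] The variety on which the gradients of a basis of $\cV$ are dependent has codimension at least $K-R$.
\item[$(d)$] Split the variables as $(y,z)$. Let $v_1,\dots,v_s\in\cV$ be independent forms which are linear in $y$. The variety of $z$ for which the linear forms $v_\nu(\cdot,z)$ are dependent has codimension at least $K/2-R$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two standard facts. First, if $Z$ is a cone and $W$ is a linear subspace, then the codimension of $Z\cap W$ in $W$ is at most that of $Z$. Second, the zero set of some polynomials of degree at most $i$, where $i\geq1$, has dimension at most that of the zero set of their parts of degree $i$.

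$(a)$ The dimension bound is clear. Let $f=\sum_\mu T_{G_\mu}(z_{\mu_1},\dots,z_{\mu_j})\neq0$, where $\mu$ runs over non-decreasing tuples and $G_\mu\in\cV_j\otimes\CC$. On the subspace $W=\{(t_1z,\dots,t_mz)\}$ it restricts to $j!\sum_\mu t_{\mu_1}\cdots t_{\mu_j}G_\mu(z)$. For suitable $t$ this is a non-zero element of $\cV_j\otimes\CC$. As $W\cap\Sing f\subset\Sing(f|_W)$, the first fact applies.

In the other parts it suffices to bound the codimension, by $K$, $K$ and $K/2$ respectively, of the locus where a fixed linear relation holds, as the relation depends on at most $R$ parameters. For $(b)$, the cone $\{T_f(h,\cdot)=0\}$ meets the diagonal in $\Sing f$. For $(c)$, apply the second fact to the gradient.

For $(d)$, the second fact reduces us to a single non-zero form $v=\sum_ay_a\varphi_a(z)$. Let $Z$ be a component of $\{\varphi=0\}$ of codimension $\rho$. At a smooth point of $Z$ the vectors $\nabla\varphi_a$ span a space of dimension at most $\rho$. Since $\Sing v$ contains all $(y,z)$ with $z\in Z$ and $\sum_ay_a\nabla\varphi_a(z)=0$, we get $K\leq2\rho$.
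\end{proof}

Recall that a fixed affine variety of dimension $m$ has $O(B^m)$ integral points in a box of side $B\geq1$, and that a fixed model of it has $O(p^m)$ points over $\FF_p$. Its real points in a fixed box meet $O(J^m)$ cubes of a grid of mesh $1/J$; see \cite{Won93}.

\subsection{Multilinear sums}
Let $\Lambda$ be a lattice of rank $\rho$ in a Euclidean space, let $z$ lie in its span, and let $\xi'$ be the projection of a vector $\xi$ to this span. Poisson summation gives
\begin{equation}\label{eqn:Poisson}
\sum_{y\in\Lambda}g\Big(\frac{y-z}H\Big)e(\xi\cdot y)=\frac{H^\rho}{\covol\Lambda}\sum_{\eta\in\Lambda^*}g(H(\eta-\xi'))\,e((\xi'-\eta)\cdot z).
\end{equation}
Write $\sigma(H,\xi)$ for this sum when $z=0$. It is positive, and it bounds the absolute value of the sum for every $z$. Comparing terms on the right, we also find that
\begin{equation}\label{eqn:halve}
\sigma(H,\xi)\leq2^\rho\sigma(H/2,\xi)\qquad\text{and}\qquad\sigma(H,\xi)\leq2^\rho\sigma(H/2,2\xi).
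\end{equation}
These inequalities will play the role of Davenport's shrinking lemma.

For a real $d$-linear form $T$ on $(\RR^N)^d$, define the positive number
$$b_H(T)=H^{-dN}\sum_{h\in(\ZZ^N)^d}g(h/H)e(T(h)).$$
The next lemma is the analogue of well-known properties of the bias of a tensor over a finite field \cite{Lov19}.

\begin{lemma}\label{lem:bias}
\begin{enumerate}
\item[$(a)$] Let $\Theta(h_1,\dots,h_d)$ be affine in each $h_t$, with $d$-linear part $T$. Then for every real $z$,
$$H^{-dN}\Big|\sum_hg((h-z)/H)e(\Theta(h))\Big|\leq b_H(T).$$
\item[$(b)$] For $H\geq1$ we have $b_H(T)b_H(T')\ll b_{H/\sqrt2}(T-T')$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ Sum over $h_1$ first. By \eqref{eqn:Poisson}, the absolute value of the whole sum does not decrease if we replace $z_1$ by $0$ and delete the terms of $\Theta$ not involving $h_1$. Do the same for $h_2,\dots,h_d$.

$(b)$ Write the product as a sum over $h$ and $h+z$, with phase $T(h)-T'(h+z)$. The weight is $g(\sqrt2(h+z/2)/H)\,g(z/(\sqrt2H))$. Apply $(a)$ for each $z$.
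\end{proof}

\begin{lemma}\label{lem:middle}
Let $\cV$ be a system of dimension at most $R$ and rank at least $K>R$, and let $G$ be a basis of $\cV_d$. Put $T_\beta=T_{\beta\cdot G}$. If $H\geq2$ and $H^{1/2-d}\leq|\beta|_\infty\leq2H^{1/2-d}$, then
$$b_{H/\sqrt2}(T_\beta)\ll H^{-(K-R)/(2d)}.$$
\end{lemma}
\begin{proof}
Put $\nu=(d-1)N$ and $\rho=K-R$. For $h\in\RR^\nu$ define $\Gamma_\beta(h)\in\RR^N$ by $T_\beta(h,w)=\Gamma_\beta(h)\cdot w$. Let
$$V(t)=\sup_{|\omega|_\infty=1}\operatorname{vol}\{h\in[-1,1]^\nu:|\Gamma_\omega(h)|\leq t\}.$$
We first show that, for every $\varepsilon>0$,
\begin{equation}\label{eqn:sublevel}
V(t)\ll t^{\rho/(d-1)-\varepsilon}\qquad(0<t\leq1).
\end{equation}
Divide $[-1,1]^\nu$ into closed cubes of side $1/J$. At most $C_0J^{\nu-\rho}$ of them meet the variety of Lemma \ref{lem:rank}$(b)$, with $C_0$ independent of $J$. By compactness, if $t\leq t_0(J)$ then these cubes contain all the sets in the definition of $V(t)$.

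Consider the part of such a set in one cube. For fixed $h_2,\dots,h_{d-1}$, translate the set of admissible $h_1$ by minus one of its points. This moves it into $[-1/J,1/J]^N$, at the cost of doubling $t$. Treating each $h_t$ in this way and rescaling, we see that the part has volume at most $J^{-\nu}V((2J)^{d-1}t)$. Thus
$$V(t)\leq C_0J^{-\rho}V((2J)^{d-1}t)\qquad(t\leq t_0(J)).$$
Iterating this for a large fixed $J$ gives \eqref{eqn:sublevel}.

Now apply \eqref{eqn:Poisson} to the variable $h_d$, and put $B=H^{1+\varepsilon}$. Up to an error smaller than any power of $H$, the sum $b_{H/\sqrt2}(T_\beta)$ is bounded by a constant times
$$H^{-\nu}\#\{h\in\ZZ^\nu:|h|_\infty\leq B,\ \|\Gamma_\beta(h)\|\leq H^{-1+\varepsilon}\}.$$
For small $\varepsilon$ we have $\Gamma_\beta(h)=o(1)$ in this box, so the nearest integer vector is $0$. With $\omega=\beta/|\beta|_\infty$, it follows that $\Gamma_\omega\ll B^{d-1}H^{-1/2}$ on the whole unit cube centred at each $h$ counted. The count is therefore $O(B^\nu V(O(H^{-1/2})))$. The result follows from \eqref{eqn:sublevel} on taking $\varepsilon$ small.
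\end{proof}

\subsection{The scheme of free planes}\label{sec:free}
Let $X\subset\PP^n$ be a smooth complete intersection over a field $k$ of characteristic $0$, defined by forms $F_i$ of degrees $d_i\geq2$. We identify an $r$-plane with a subspace $\Pi\subset k^{n+1}$ of dimension $r+1$. The sequence
$$0\to N_{\Pi/X}(-1)\to\mathcal{O}^{\,n-r}\to\textstyle\bigoplus_i\mathcal{O}(d_i-1)\to0$$
shows that $\Pi\subset X$ is free if and only if the map
\begin{equation}\label{eqn:free}
k^{n+1}\to\textstyle\bigoplus_i\Sym^{d_i-1}\Pi^*,\qquad w\mapsto(\partial_wF_i|_\Pi)_i,
\end{equation}
is surjective. In particular, subplanes of free planes are free. Let $U_r$ be the scheme of bases $(v_0,\dots,v_r)$ of free $r$-planes, and let $U_{-1}$ be a point. Then $U_r$ is a Zariski locally trivial $\mathrm{GL}_{r+1}$-bundle over $F_r^{\fr}(X)$, and forgetting $v_r$ gives a map $U_r\to U_{r-1}$.

Let $u\in U_{r-1}$ span $\Pi$, and choose a complement $W$ to $\Pi$. Expand $F_i(\lambda+x)$ in powers of $\lambda\in\Pi$, where $x\in W$. The coefficients of positive degree in $x$ define a scheme $Z_u\subset\PP(W)$, which parametrises the $r$-planes on $X$ containing $\Pi$. In the notation \eqref{eqn:LRN}, exactly $L_r$ of these equations are linear, and they are independent as $\Pi$ is free. So $Z_u$ is cut out by $R_r$ forms of degree at least $2$ in $N_r$ variables.

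The Jacobian at $x$ of the $L_r+R_r$ equations is the map \eqref{eqn:free} for $\Pi+\langle x\rangle$. Hence it has full rank if and only if $\Pi+\langle x\rangle$ is free.

\begin{proposition}\label{prop:geometry}
Suppose that $N_r\geq R_r+2$. Then $U_r$ is non-empty, smooth and geometrically integral, and $U_r\to U_{r-1}$ is smooth. There is a dense open subset $U_{r-1}^\circ\subset U_{r-1}$ over which $Z_u$ is a smooth complete intersection of codimension $R_r$ in $\PP^{N_r-1}$.
\end{proposition}
\begin{proof}
The hypothesis for $r$ implies the hypothesis for $r-1$, so we may use induction. Let $U_{r-1}^\circ$ be the set of $u$ for which the Jacobian has full rank at every geometric point of $Z_u$. It is open, by properness. We show that it is non-empty, for which we may assume that $k$ is algebraically closed.

For $r=0$ we have $Z_u=X$. For $r\geq1$, take $u'\in U_{r-2}^\circ$ spanning $\Pi'$, and let $x$ be a general point of the smooth variety $Z=Z_{u'}$. As we are in characteristic $0$, every line $\langle x,y\rangle\subset Z$ is free \cite[II.3.10--3.11]{Kol96}. Thus the analogue of \eqref{eqn:free} for this line and the equations of $Z$ is surjective. But these equations are the coefficients of $F_i(\lambda'+\cdot)$ for $\lambda'\in\Pi'$. So the analogue is just the map \eqref{eqn:free} for $\Pi'+\langle x,y\rangle$, decomposed according to the degree in $\lambda'$. All $r$-planes on $X$ containing $\Pi'+\langle x\rangle$ are therefore free, that is, $(u',x)\in U_{r-1}^\circ$.

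The map $U_r\to U_{r-1}$ is smooth by the Jacobian criterion. Its fibre over $u\in U_{r-1}^\circ$ is the product of $\Pi$ with the punctured affine cone over $Z_u$. This is geometrically integral, since $Z_u$ is a smooth complete intersection of positive dimension. As smooth maps are open, $U_r$ is geometrically integral too.
\end{proof}

\section{Exponential sums}\label{sec:sums}
In this section we bound exponential sums in which the equations of lower degree are retained as exact constraints. Throughout, $P$ and $H$ are powers of $2$. For a system $\cV$ in $N$ variables and a real function $\Theta$, put
$$E(\cV;\Theta)=E_P(\cV;\Theta)=P^{D(\cV)-N}\sum_{\substack{x\in\ZZ^N\\ \cV(x)=0}}g(x/P)e(\Theta(x)).$$
If $\cV'$ is obtained by deleting $s$ forms $G=(G_1,\dots,G_s)$ of degree $j$ from a basis of $\cV$, then
\begin{equation}\label{eqn:orth}
E(\cV;\Theta)=P^{js}\int_{\TT^s}E(\cV';\Theta+\alpha\cdot G)\,d\alpha.
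\end{equation}

\begin{proposition}\label{prop:sums}
Let $d\geq2$ and $0<\theta\leq1/4$. There is a constant $C(d,\theta)$ with the following property. Let $\cV$ be a system of degree at most $d$ and rank at least $C(d,\theta)\dim\cV$. Let $G=(G_1,\dots,G_s)$ be a basis of $\cV_d$, and for $\alpha\in\TT^s$ put
$$M(\alpha)=\sup_\psi|E_P(\cV_{<d};\alpha\cdot G+\psi)|,$$
where $\psi$ runs over all real polynomials of degree less than $d$.
\begin{enumerate}
\item[$(a)$] We have $M\ll1$. For $0<\delta\leq1$, the set $\{M>\delta\}$ is covered by $O(\delta^{-\theta})$ cubes of side $P^{-d}$.
\item[$(b)$] For each $\delta>0$ there is $Q=Q(\delta)$ such that, for all large $P$, every $\alpha$ with $M(\alpha)>\delta$ satisfies $\|q\alpha\|\leq QP^{-d}$ for some integer $1\leq q\leq Q$.
\end{enumerate}
\end{proposition}

By dyadic summation and \eqref{eqn:orth}, part $(a)$ implies that
\begin{equation}\label{eqn:moment}
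P^{ds}\int_{\TT^s}M(\alpha)^\tau\,d\alpha\ll1\quad(\tau\geq2\theta),\qquad E_P(\cV;0)\ll1.
\end{equation}

We prove the proposition by induction on $d$. So fix $d\geq2$, and assume it in all smaller degrees. Fix also a system $\cG$ in $N$ variables of degree less than $d$, dimension at most $R$ and rank at least $K$. We assume that $R\geq1$ and that $K/R$ is large in terms of $d$.

Every system in \S\ref{sec:remove} and \S\ref{sec:Weyl} will be derived from $\cG$ in at most $d2^d$ vector variables. By Lemma \ref{lem:rank}$(a)$ it has rank at least $K$, and dimension and weight at most $BR$, where $B=d(d2^d)^d$. Hence Proposition \ref{prop:sums} and \eqref{eqn:moment} apply to it with $\theta=2^{-d-1}$. (If $d=2$, all these systems are zero.)

\subsection{Removing equations}\label{sec:remove}
We apply the Cauchy--Schwarz inequality with the constraints kept as majorants, as in the generalised von Neumann theorem of Green and Tao \cite{GT08}.

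\begin{lemma}\label{lem:double}
Let $\cV$ be a system in variables $(y,z)$, and let $\cW=\cV(y,z)+\cV(y,z')$, a system in $(y,z,z')$. Then
$$|E(\cV;\Theta)|^2\ll E(\cW;\Theta(y,z)-\Theta(y,z')).$$
\end{lemma}
\begin{proof}
Let $\cK\subset\cV$ consist of the forms not involving $z$, and let $N_y$ and $N_z$ be the lengths of $y$ and $z$. The two copies of $\cV$ intersect in $\cK$, so $D(\cW)=2D(\cV)-D(\cK)$. The right-hand side thus equals
\begin{equation}\label{eqn:squares}
P^{D(\cK)-N_y}\sum_{\cK(y)=0}g(y/P)\,\Big|P^{D(\cV)-D(\cK)-N_z}\sum_{z:\,\cV(y,z)=0}g(z/P)e(\Theta(y,z))\Big|^2.
\end{equation}
Now use the Cauchy--Schwarz inequality and the bound $E(\cK;0)\ll1$.
\end{proof}

We refer to this operation as \emph{doubling} $z$.

\begin{lemma}\label{lem:remove}
Let $2\leq j<d$. Let $\cV$ be a system in variables $(y,x)$ such that $\cV_i$ does not involve $x$ for $i>j$. Let $\cV'$ be obtained by replacing $\cV_j$ with its subspace $\cK_j$ of forms not involving $x$. Then for every real function $\Theta(y)$,
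$$|E(\cV;\Theta)|^2\ll\sup_{\chi\in\cV_j\otimes\RR}|E(\cV';\Theta+\chi)|.$$
\end{lemma}
\begin{proof}
Let $Y=(Y_1,\dots,Y_t)$ extend a basis of $\cK_j$ to one of $\cV_j$, and put $S(\gamma)=E(\cV';\Theta+\gamma\cdot Y)$. By \eqref{eqn:orth} it suffices to prove that
\begin{equation}\label{eqn:half}
P^{jt}\int_{\TT^t}|S(\gamma)|^{1/2}\,d\gamma\ll1.
\end{equation}
Let $\cW$ be obtained from $\cV'$ by doubling $x$. Put $\Delta=Y(y,x)-Y(y,x')$ and
$$S_i(\gamma)=E(\cW_{\leq i};\gamma\cdot\Delta)\qquad(j\leq i\leq d-1).$$
The function $\Theta$ cancels on doubling, so $|S|^2\ll S_{d-1}$ by Lemma \ref{lem:double}. Each $S_i$ is a sum of non-negative terms indexed by $y$, as in \eqref{eqn:squares}.

Let $i>j$, and use \eqref{eqn:orth} to detect the equations $\cW_i$ in $S_i$. These involve only $y$, so the integrand is at most $S_{i-1}(\gamma)$ in absolute value. It is also at most the function $M(\alpha)$ of Proposition \ref{prop:sums} for $\cW_{\leq i}$, because $\gamma\cdot\Delta$ has degree less than $i$. Taking the geometric mean of these bounds and using \eqref{eqn:moment}, we get $S_i\ll S_{i-1}^{1/2}$.

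It remains to treat $S_j$. We have $\cW_j=\cK_j$; let $s$ be its dimension. The forms $\Delta$ are independent modulo $\cK_j$. Indeed, setting $x'=x$ in a relation shows that its $\cK_j$-part vanishes, and $\gamma\cdot\Delta=0$ would mean that $\gamma\cdot Y$ does not involve $x$. Let $M(\gamma,\alpha)$ be the function of Proposition \ref{prop:sums} for the system $\cW_{\leq j}+\langle\Delta\rangle$, and put $M^*(\gamma)=\sup_\alpha M(\gamma,\alpha)$. The covering property in part $(a)$ passes to slices and to projections. Using slices, we obtain
$$S_j(\gamma)\leq P^{js}\int_{\TT^s}M(\gamma,\alpha)\,d\alpha\ll M^*(\gamma)^{1/2}.$$
Altogether $|S|^{1/2}\ll(M^*)^{2^{-d}}$. Using projections, we see that $\{M^*>\delta\}$ is covered by $O(\delta^{-\theta})$ cubes of side $P^{-j}$. As $\theta=2^{-d-1}$, this gives \eqref{eqn:half}.
\end{proof}

\subsection{A relative Weyl inequality}\label{sec:Weyl}
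Put $A=2^{d^2-2}$.

\begin{lemma}\label{lem:Weyl}
Let $f$ be a real polynomial of degree at most $d$, and let $T$ be the multilinear form associated to its part of degree $d$. For $1\leq H\leq P$ and every integer $0\leq a\leq d\log_2(P/H)$, we have
$$|E_P(\cG;f)|^A\ll H^{BR}\,b_H(2^aT)+H^{2BR-K/2}.$$
\end{lemma}
\begin{proof}
We first make all the equations multilinear, and then shrink the variables.

\smallskip\noindent\emph{Step 1: configurations.}
Consider a variable $x\in\ZZ^N$ and $d$ \emph{blocks} of variables $y_t=(y_{t,1},\dots,y_{t,m_t})\in(\ZZ^N)^{m_t}$, for $1\leq t\leq d$. For $1\leq j<d$, a \emph{$j$-configuration} is a system $\cV$ derived from $\cG$, together with a phase
$$\Theta=T(\ell_1(y_1),\dots,\ell_d(y_d))+\psi,\qquad\ell_t(y_t)=y_{t,1}\pm y_{t,2}\pm\dots\pm y_{t,m_t},$$
such that the following hold.
\begin{enumerate}
\item[(i)] For $i\leq j$, the space $\cV_i$ is spanned by all the forms $G(x+y_{1,l_1}+\dots+y_{d,l_d})$ with $G\in\cG_i$ and $1\leq l_t\leq m_t$.
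\item[(ii)] For $i>j$, the space $\cV_i$ is spanned by forms which do not involve $x$ and are multilinear in $i$ of the blocks.
\item[(iii)] $\psi$ is a real polynomial, no monomial of which involves all $d$ blocks.
\end{enumerate}

In $E_P(\cG;f)$ replace $x$ by $x+y_1+\dots+y_d$, and average over $y\in(\ZZ^N)^d$ with weight $g(y/P)$. The total weight is now a Gaussian in $(x,y)/P$. For a large enough fixed power $\lambda$ of $2$, it is the product of $g((x,y)/(\lambda P))$ and another Gaussian. The latter is the integral of linear phases $e(\xi\cdot(x,y))$ against a probability measure. Hence
$$E_P(\cG;f)\ll|E_{\lambda P}(\cV;\Theta)|$$
for some $(d-1)$-configuration with all $m_t=1$.

\smallskip\noindent\emph{Step 2: reduction to multilinear equations.}
Doubling a block $y_t$, and regarding $(y_t,y_t')$ as the new block, turns a $j$-configuration into another one. It cancels the monomials of $\psi$ which do not involve $y_t$. So after doubling each block once we have $\psi=0$.

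If $j\geq2$, we then apply Lemma \ref{lem:remove}. We claim that the result is a $(j-1)$-configuration. The new term $\chi$ has degree $j<d$, so it satisfies (iii). To check (ii), let $v\in\cV_j$ be a form not involving $x$. By (i),
\begin{equation}\label{eqn:derivs}
\sum_l\frac{\partial v}{\partial y_{t,l}}=\frac{\partial v}{\partial x}=0,\qquad\frac{\partial^2v}{\partial y_{t,l}\,\partial y_{t,l'}}=0\quad(l\neq l').
\end{equation}
It follows that $v$ has degree at most $1$ in each block. Next set $y_{t,l}=y_{t,1}$ for all $l$. By (i) this gives another element of $\cV_j$, and by the first identity in \eqref{eqn:derivs} it equals $v|_{y_t=0}$. Thus $\cK_j$ is stable under setting any block equal to zero, and so is spanned by multihomogeneous forms. This proves the claim.

After $d(d-1)$ doublings and $d-2$ applications of Lemma \ref{lem:remove}, we reach a $1$-configuration with $\psi=0$ and all $m_t=2^{d-1}$. Call its system $\cM$ and its phase $T'$. Neither involves $x$, and the sum over $x$ contributes a bounded factor. Fix a basis of $\cM$ as in (ii). Let $s_t$ be the number of basis elements involving $y_t$, so that $\sum_ts_t=D(\cM)$. With $N'=2^{d-1}N$, put
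$$\Phi(P_1,\dots,P_d;T')=\prod_tP_t^{s_t-N'}\sum_{\cM(y)=0}\ \prod_tg(y_t/P_t)\ e(T'(y)).$$
We have shown that
\begin{equation}\label{eqn:Phi}
|E_P(\cG;f)|^A\ll\Phi(\lambda P,\dots,\lambda P;T').
\end{equation}

\smallskip\noindent\emph{Step 3: shrinking.}
Suppose that all the $P_t$ lie in $[P'/2,P']$. Fix the blocks other than $y_t$, subject to the equations not involving $y_t$. Then $y_t$ runs over a lattice defined by $s_t$ linear equations, and the phase is linear in $y_t$. The sum over $y_t$ is therefore positive.

When these $s_t$ equations are independent, the lattice has rank $N'-s_t$ and we apply \eqref{eqn:halve}. By Lemma \ref{lem:rank}$(d)$, the other choices of blocks lie on a variety of codimension at least $K/2-BR$. Estimated trivially, they contribute $O(P'^{\,2BR-K/2})$ to $\Phi$. So for any real multiple $T''$ of $T'$ and either value of $\epsilon\in\{0,1\}$,
$$\Phi(\dots,P_t,\dots;T'')\leq\Phi(\dots,P_t/2,\dots;2^\epsilon T'')+O(P'^{\,2BR-K/2}).$$
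No constant is lost in the main term. We halve $P_1,\dots,P_d$ cyclically until they all equal $H$, taking $\epsilon=1$ exactly $a$ times. The errors form a geometric series, whence
\begin{equation}\label{eqn:shrunk}
\Phi(\lambda P,\dots,\lambda P;T')\leq\Phi(H,\dots,H;2^aT')+O(H^{2BR-K/2}).
\end{equation}

Finally, detect the equations $\cM$ by orthogonality, and fix the variables $y_{t,l}$ with $l\geq2$. The resulting phase is affine in each $y_{t,1}$. Its $d$-linear part is $2^aT$, since $\cM$ has degree less than $d$. Lemma \ref{lem:bias}$(a)$ now gives
$$\Phi(H,\dots,H;2^aT')\ll H^{D(\cM)}b_H(2^aT).$$
Together with \eqref{eqn:Phi} and \eqref{eqn:shrunk}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sums}}
We may assume that $R=\dim\cV\geq1$. Let $K$ be the rank of $\cV$, and take $\cG=\cV_{<d}$. Then $M\leq E_P(\cG;0)\ll1$ by induction. Put $\kappa=Ad/\theta$, and choose $C(d,\theta)$ so large that the results above apply and
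$$K/2-2BR\geq\kappa R,\qquad(K-R)/(2d)\geq2(\kappa+B)R+1.$$
Let $0<\delta\leq1$. Let $H$ be the least power of $2$ with $H\geq H_0\delta^{-A/(\kappa R)}$, where $H_0$ is a large constant. Then $H^{dR}\ll\delta^{-\theta}$. If $H>P$, the whole torus is covered by $H^{dR}$ cubes of side $P^{-d}$. So assume that $H\leq P$. By Lemma \ref{lem:Weyl}, the set $\{M>\delta\}$ is contained in
$$\mathfrak{L}(P)=\{\alpha\in\TT^s:b_H(2^aT_\alpha)\geq H^{-(\kappa+B)R}\text{ for all }0\leq a\leq d\log_2(P/H)\}.$$

Let $\alpha,\alpha'\in\mathfrak{L}(P)$, and let $\beta\in\RR^s$ be a shortest representative of $\alpha-\alpha'$. We claim that
\begin{equation}\label{eqn:repulsion}
|\beta|_\infty<H^{1/2}P^{-d}\qquad\text{or}\qquad|\beta|_\infty>H^{1/2-d}.
\end{equation}
If not, then $H^{1/2-d}\leq2^a|\beta|_\infty\leq2H^{1/2-d}$ for some $a$ in the allowed range. Lemmata \ref{lem:bias}$(b)$ and \ref{lem:middle} then give
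$$H^{-2(\kappa+B)R}\ll b_{H/\sqrt2}(2^aT_\beta)\ll H^{-(K-R)/(2d)},$$
which is false when $H_0$ is large.

Divide $\TT^s$ into $O(H^{(d-1/2)R})$ cubes of side at most $H^{1/2-d}$. By \eqref{eqn:repulsion}, the part of $\mathfrak{L}(P)$ in each is covered by $O(H^{R/2})$ cubes of side $P^{-d}$. This proves $(a)$.

For $(b)$, fix $\delta$, and hence $H$. We have just seen that there is $J$ such that, for every $P'\geq H$, the set $\mathfrak{L}(P')$ is covered by $J$ cubes of side $P'^{-d}$. If $\alpha\in\mathfrak{L}(P)$ and $P\geq2^JH$, then
$$2^{di}\alpha\in\mathfrak{L}(P/2^i)\subset\mathfrak{L}(P/2^J)\qquad(0\leq i\leq J).$$
Two of these $J+1$ points lie in the same cube, so $(b)$ holds with $Q=2^{dJ}$. \qed

\section{Positive results}
We now pass from exponential sums to rational points, and then from points to planes.

\subsection{The Hasse principle for points}\label{sec:points}

\begin{proposition}\label{prop:zeros}
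Let $\cV$ be a system of degree at most $d$, dimension $R\geq1$ and rank $K$, where $K/R$ is large in terms of $d$. Suppose that $\cV$ has a non-singular zero $x_\infty\in\RR^N$ and a non-singular zero $x_p\in\ZZ_p^N$ for each prime $p$. Let $\Omega$ be a neighbourhood of $x_\infty$ and let $q_0\geq1$. Then for every large power $P$ of $2$, there is a zero $x\in\ZZ^N\cap P\Omega$ of $\cV$ with $x\equiv x_p\bmod q_0\ZZ_p$ for all $p$.
\end{proposition}
\begin{proof}
The congruences amount to a single condition $x\equiv x_0\bmod q_0$. Let $w\geq0$ be smooth, with compact support in $\Omega$ and with $w(x_\infty)>0$. Let $G_j$ be a basis of $\cV_j$, consisting of $s_j$ forms. For positive integers $Q_2,\dots,Q_d$ to be chosen, put $q_j=Q_j!$ and
$$A_j(x)=(q_jQ_j)^{s_j}\,g(Q_jG_j(x)/P^j)\,\mathbf{1}_{q_j\mid G_j(x)}.$$
For $1\leq j\leq d$, define
$$\cN_j=P^{D(\cV_{\leq j})-N}\sum_{\substack{x\equiv x_0\bmod q_0\\ \cV_{\leq j}(x)=0}}w(x/P)\prod_{i>j}A_i(x).$$
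We must show that $\cN_d>0$ for large $P$.

\smallskip\noindent\emph{Step 1: the main term.}
We claim that $\lim_{P\to\infty}\cN_1\geq c_0$, where $c_0>0$ is independent of the $Q_j$. The limit equals $\sigma_\infty\prod_p\sigma_p$, where
\begin{align*}
\sigma_\infty&=\int w(x)\prod_jQ_j^{s_j}g(Q_jG_j(x))\,dx,\\
\sigma_p&=\prod_j|q_j|_p^{-s_j}\cdot\operatorname{vol}\{x\in x_0+q_0\ZZ_p^N:G_j(x)\equiv0\bmod q_j\text{ for all }j\}.
\end{align*}
The map $(G_j)_j$ is a submersion at $x_\infty$ and at each $x_p$. Hence each individual factor has a positive lower bound independent of the $Q_j$.

Let $p$ be large, and consider the forms $G_j$ with $p\mid q_j$; say there are $R'$ of them in all. By Hensel's lemma, $\sigma_p$ is at least $p^{R'-N}$ times their number of non-singular common zeros over $\FF_p$. Let $f$ be a non-trivial combination of them over $\FF_p$, involving top degree $j$. Weyl differencing and Lemma \ref{lem:rank}$(b)$ give
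$$\Big|p^{-N}\sum_{x\in\FF_p^N}e(f(x)/p)\Big|^{2^{j-1}}\ll p^{R-K}.$$
So there are $p^{N-R'}(1+O(p^{-2}))$ common zeros, as $K/R$ is large. Only $O(p^{N+R-K})$ of them are singular, by Lemma \ref{lem:rank}$(c)$. Thus $\sigma_p\geq1-O(p^{-2})$ uniformly in the $Q_j$, and the claim follows.

\smallskip\noindent\emph{Step 2: the errors.}
Suppose that $Q_d,\dots,Q_{j+1}$ have been chosen. The weight
$$W(x)=\mathbf{1}_{x\equiv x_0\bmod q_0}\,w(x/P)\prod_{i>j}A_i(x)$$
is a fixed periodic function times a fixed smooth compactly supported function of $x/P$. By Fourier inversion, $W(x)=g(x/P)\int e(\xi\cdot x)\,d\mu(\xi)$ for a measure $\mu$ whose total variation is bounded independently of $P$. Moreover
$$A_j(x)=P^{js_j}\int_{\TT^{s_j}}m(\alpha)e(\alpha\cdot G_j(x))\,d\alpha,\qquad m(\alpha)=\sum_{b\in\ZZ^{s_j}}g\Big(\frac{P^j(\alpha-b/q_j)}{Q_j}\Big).$$
Let $M$ be the function of Proposition \ref{prop:sums} for $\cV_{\leq j}$, with $\theta=1/4$. Linear phases have degree less than $j$, so
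$$\cN_j-\cN_{j-1}\ll P^{js_j}\int_{\TT^{s_j}}|1-m(\alpha)|\,M(\alpha)\,d\alpha,$$
with a constant independent of $Q_j$.

For large $P$ we have $0\leq m\leq1+o(1)$. Hence the set $\{M\leq\delta\}$ contributes $O(\delta^{1/2})$, by \eqref{eqn:moment}. If $Q_j\geq Q(\delta)$, then Proposition \ref{prop:sums}$(b)$ shows that $m=1+O(Q(\delta)^2/Q_j^2)+o(1)$ on $\{M>\delta\}$. Taking first $\delta$ small and then $Q_j$ large, we can therefore arrange that
$$\limsup_{P\to\infty}|\cN_j-\cN_{j-1}|\leq c_0/(2d).$$
Doing this for $j=d,\dots,2$ in turn gives $\liminf_{P\to\infty}\cN_d\geq c_0/2$.
\end{proof}

\begin{proposition}\label{prop:points}
There is an integer $C(d)\geq d^2+1$ with the following property. Let $Z\subset\PP^{N-1}$ be a smooth complete intersection over a number field $k$, defined by $R$ forms with degrees between $2$ and $d$. If $N\geq C(d)[k:\QQ]R$, then $Z$ satisfies the Hasse principle and weak approximation.
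\end{proposition}
\begin{proof}
Let $f$ be a non-trivial linear combination, over $\bar k$, of equations of $Z$ of the same degree. By the Jacobian criterion, $\Sing f$ meets the affine cone over $Z$ only at the origin. Hence $\dim\Sing f\leq R$.

Restricting scalars to $\QQ$ gives a system of dimension $[k:\QQ]R$. Over $\CC$, its forms are sums $\sum_\tau f_\tau(x_\tau)$ in disjoint sets of variables, indexed by the embeddings $\tau:k\to\CC$, where $f_\tau$ is a combination of the conjugate equations. So the system has rank at least $N-R$. Given points of $Z(k_v)$ for all $v$, choose affine representatives which are integral at the finite places. These give non-singular zeros of the system over $\RR$ and over each $\ZZ_p$. Proposition \ref{prop:zeros} then yields a point of $Z(k)$ as close as we please to any finite number of the given points.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ci}}
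We take $C(d)$ from Proposition \ref{prop:points} and use the notation of \S\ref{sec:free}. The hypothesis holds for all smaller values of $r$ as well. The geometric assertions follow from Proposition \ref{prop:geometry}. It suffices to prove the arithmetic ones for $U_r$, which we do by induction on $r$, starting from the point $U_{-1}$. We shall use that a dense open subset of a smooth variety over $k_v$ is dense in the $v$-adic topology.

The theorem of Ax and Kochen \cite{AK65} states that, for given degrees $e_i$ and all but finitely many $p$, forms of these degrees over $\QQ_p$ in more than $\sum e_i^2$ variables have a non-trivial common zero. We have $N_r>d^2R_r$, and this inequality is preserved on restricting scalars from $k_v$ to $\QQ_p$. So there is a finite set $S_0$ of places, depending only on $k$, $n$, $r$ and the $d_i$, such that
\begin{equation}\label{eqn:AK}
Z_u(k_v)\neq\emptyset\quad\text{for all }v\notin S_0\text{ and all }u\in U_{r-1}(k_v).
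\end{equation}
If $U_{r-1}(k_v)\neq\emptyset$, then it meets $U_{r-1}^\circ$. Hence \eqref{eqn:AK} and induction give the assertion about local points.

Now suppose that $U_r$ is everywhere locally soluble. Let $S\supset S_0$ be a finite set of places, and let $(u_v,x_v)\in U_r(k_v)$ for $v\in S$. After a small perturbation we may assume that $u_v\in U_{r-1}^\circ$. By induction there is $u\in U_{r-1}^\circ(k)$ arbitrarily close to $u_v$ for all $v\in S$. As $U_r\to U_{r-1}$ is smooth, the fibre over $u$ has a $k_v$-point close to $(u_v,x_v)$ for each $v\in S$.

Together with \eqref{eqn:AK}, this shows that the smooth complete intersection $Z_u$ is everywhere locally soluble. It satisfies the Hasse principle and weak approximation by Proposition \ref{prop:points}. The fibre over $u$ is the product of an affine space and the punctured cone over $Z_u$, so it has the same properties. We obtain a point of $U_r(k)$ close to all the $(u_v,x_v)$, as required. \qed

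\subsection{Proof of Theorem \ref{thm:main}}
Take $c=C(d)[k:\QQ]$. Repeated use of Pascal's rule gives
$$\binom{r+c+d}{d-1}\geq\binom{r+d-2}{d-1}+(c+2)\binom{r+d-2}{d-2}=L_r+(c+2)R_r.$$
As $d\geq3$, we have $R_r\geq r+1$. So \eqref{eqn:range} implies that $N_r\geq cR_r$, and $(1)$ follows from Theorem \ref{thm:ci}.

For $(2)$, we use that $F_r(X)$ is geometrically connected whenever $(r+1)(n-r)>\binom{r+d}{d}$ and $n>2r+1$ \cite[Th.~2.1]{DM98}. Both conditions hold, since $n-r>L_r+R_r=\binom{r+d-1}{d-1}$. If $F_r(X)$ is smooth, it is therefore geometrically integral. Then $F_r^{\fr}(X)$ is a dense open subset, so its $k_v$-points are dense in $F_r(X)(k_v)$ for every $v$. Thus $(2)$ follows from $(1)$. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
Here $N_r\geq L_r=rR_r/(d-1)\geq cR_r$, so Theorem \ref{thm:ci} applies. Beheshti and Riedl \cite[Thm.~1.3]{BR21} proved that $F_r(X)$ is geometrically irreducible for every smooth $X$ with $n\geq2\binom{r+d-1}{d-1}+r$. Hence $F_r^{\fr}(X)$ is dense in the smooth locus, and we conclude as above. \qed

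\section{Existence of counter-examples}\label{sec:counter}
Our counter-examples are twists of the Fermat hypersurface. They rely on the rigidity of linear isometries for the $\ell^d$-norm, familiar from the Banach--Lamperti theorem \cite{Lam58}.

\begin{lemma}\label{lem:rigid}
Let $d\geq4$ be even, and let $y_j=\sum_{a=0}^rc_{ja}\xi_a$ be real linear forms with $\sum_jy_j^d=\sum_a\xi_a^d$. Then each $y_j$ involves at most one of the variables $\xi_a$.
\end{lemma}
\begin{proof}
For $a\neq b$, comparing coefficients of $\xi_a^2\xi_b^{d-2}$ gives $\sum_jc_{ja}^2c_{jb}^{d-2}=0$. All the terms are non-negative, so they all vanish.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fail}}
Choose a field extension $k'/k$ of degree $r+1$ in which every real place splits completely. For instance, use weak approximation to find a polynomial which splits at the real places and is Eisenstein at some prime. Consider
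$$X:\quad\Tr_{k'/k}(\xi^d)=y_1^d+\dots+y_{n-r}^d,\qquad(\xi,y)\in k'\oplus k^{n-r}.$$
Over $\bar k$ this is a Fermat hypersurface in $\PP^n$, so it is smooth.

At an archimedean place the left-hand side becomes $\xi_0^d+\dots+\xi_r^d$. Then $X$ contains the $r$-plane given by $y=(\xi_0,\dots,\xi_r,0,\dots,0)$. At a finite place, we use that a diagonal form of degree $d$ in $d^2+1$ variables has a non-trivial zero over every $\QQ_p$ \cite{DL63}. As $n-r\geq(r+1)(d^2+1)$, there are $r+1$ such zeros of the right-hand side with disjoint supports. They span an $r$-plane on $X$ with $\xi=0$. So $X$ contains an $r$-plane everywhere locally.

Suppose that $X$ contains an $r$-plane $\Pi$ over $k$, and fix a real place. If $\xi=0$ at a real point of the affine cone over $X$, then $y=0$ too. Hence $\Pi$ projects isomorphically onto $k'$, and is given by equations $y_j=\Tr_{k'/k}(c_j\xi)$ with $c_j\in k'$. At the real place, the coefficients of $y_j$ with respect to $\xi_0,\dots,\xi_r$ are the conjugates of $c_j$. Since $r\geq1$, Lemma \ref{lem:rigid} shows that one of these conjugates is zero. Thus $c_j=0$ for all $j$, and $\Tr_{k'/k}(\xi^d)$ vanishes identically. This contradiction shows that there is no $r$-plane over $k$. \qed

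\end{document}
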